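\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\theoremstyle{definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Sk}{\mathcal{S}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[Skein modules and bounded volume]{Dimensions of skein modules of hyperbolic $3$-manifolds of bounded volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E$ be a compact oriented $3$-manifold bounded by any number of tori. We prove that, outside a hypersurface in the space of slopes, the dimension of the Kauffman bracket skein module of a Dehn-filling of $E$ is given by finitely many polynomials, of degree at most one in each slope. We also find the leading term of the dimension for all slopes. As a result, the skein module of a closed hyperbolic $3$-manifold of bounded volume has dimension comparable to the product of the inverse square roots of the lengths of its short geodesics. In particular, only finitely many such manifolds have a skein module of any given dimension.
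\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Przytycki \cite{Prz} and Turaev \cite{Tur} attached to each compact oriented $3$-manifold $M$ its Kauffman bracket skein module. We always take coefficients in the field $F=\QQ(A),$ so that
$$K(M)=\mathrm{Span}_F(\textrm{banded links in } M)/_{\textrm{isotopy, Kauffman relations}}.$$
Witten conjectured that $K(M)$ is finite dimensional when $M$ is closed. Detcherry \cite{Det1} obtained the first hyperbolic examples, by Dehn-filling of two-bridge knots, and the conjecture is now a theorem by work of Gunningham-Jordan-Safronov \cite{GJS}, Belletti-Detcherry \cite{BD} and Jordan-Romaidis \cite{JR}.

This leaves the problem of finding the dimension, and of understanding what it says about $M.$ Detcherry, Kalfagianni and Sikora \cite{DKS} and Kitaeff \cite{Kit} identified it with a count of $\mathrm{SL}_2(\CC)$-characters, under hypotheses on the skein module over $\QQ[A^{\pm1}]$ which hold for almost all fillings of a two-bridge knot. For a general closed manifold, Detcherry \cite{Det2} bounded it from below by the number of isolated non-central characters, and Belletti \cite{Bel} bounded it from above in terms of a Heegaard diagram.

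Our first result reads the size of $K(M)$ from the hyperbolic metric. Call a primitive closed geodesic $\gamma$ \textit{short} if its length $\ell(\gamma)$ is less than $1/10.$

\begin{theorem}\label{thm:geodesics}
For every $V>0$ there is a constant $C$ such that every closed oriented hyperbolic $3$-manifold $M$ of volume at most $V$ satisfies
$$C^{-1}\prod_{\gamma \ \mathrm{short}}\ell(\gamma)^{-1/2}\ \leqslant\ \dim K(M)\ \leqslant\ C\prod_{\gamma \ \mathrm{short}}\ell(\gamma)^{-1/2}.$$
\end{theorem}

\begin{corollary}\label{cor:finite}
For all $V$ and $d,$ only finitely many closed oriented hyperbolic $3$-manifolds $M$ have volume at most $V$ and $\dim K(M)\leqslant d.$
\end{corollary}

By J\o rgensen and Thurston \cite{Th}, the manifolds of Theorem \ref{thm:geodesics} are Dehn-fillings of finitely many manifolds with toroidal boundary. One has to fill several tori at once, a case which the method of \cite{Det1} does not reach (see \cite[Section 5]{Det1}).

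Let $E$ be a compact connected oriented $3$-manifold whose boundary consists of tori $T_1,\ldots,T_k.$ Fix a basis $\mu_i,\lambda_i$ of $\Lambda_i=H_1(T_i,\Z)$ and set $|p\mu_i+q\lambda_i|=|p|+|q|.$ A \textit{multislope} is a tuple $s=(s_1,\ldots,s_k)$ of primitive vectors $s_i\in\Lambda_i,$ and $E(s)$ is the corresponding closed manifold. The curves $\gamma_{s_i}\subset T_i$ of slope $s_i$ act on $K(E),$ and we set
$$\|s\|_E=\textrm{rank of } K(E) \textrm{ as a module over } F[\gamma_{s_1},\ldots,\gamma_{s_k}].$$
This is the dimension of the localized skein module of \cite{BD}. Our main result needs no hypothesis on the skein module, the character variety or the essential surfaces of $E:$

\begin{theorem}\label{thm:filling}
Let $E$ be as above.
\begin{enumerate}
\item There is a non-zero polynomial $D$ on $H_1(\partial E,\RR)$ with the following property. Fix one of the finitely many connected components of $\lbrace D\neq0\rbrace,$ and fix the class of $s$ modulo $2.$ On the resulting set of multislopes, $\dim K(E(s))$ is a polynomial in $s,$ of degree at most one in each vector $s_i.$
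\item The function $\|\cdot\|_E$ extends to a continuous function on $\prod_i H_1(T_i,\RR)$ which is a seminorm in each variable, and for all multislopes
$$\dim K(E(s))=2^{-k}\|s\|_E+O\left(\frac{|s_1|\cdots|s_k|}{\min_i|s_i|}\right).$$
\item If the interior of $E$ is hyperbolic of finite volume, then $\|s\|_E\geqslant c\,|s_1|\cdots|s_k|$ for some $c>0.$
\end{enumerate}
\end{theorem}

For one boundary torus, the shape of this formula is that of Curtis' surgery formula for the $\mathrm{SL}_2(\CC)$ Casson invariant \cite{Cur}: a Culler-Shalen seminorm \cite{CGLS} plus a term depending on the parity of the slope. The dependence on parity is already visible for lens spaces, where $\dim K(L(p,q))=\lfloor p/2\rfloor+1$ by Hoste and Przytycki \cite{HP}. We do not count characters to prove (1) and (2). Instead we compare $\dim K(E(s))$ with an Euler characteristic, which we compute by an index argument in the quantum torus.

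Section \ref{sec:prelim} expresses $K(E(s))$ in terms of a module over a quantum torus and bounds the growth of that module. Section \ref{sec:holonomic} studies modules with such growth. Parts (1) and (2) of Theorem \ref{thm:filling} are proved in Section \ref{sec:formula}, and the statements about hyperbolic manifolds in Section \ref{sec:hyperbolic}. Section \ref{sec:comments} discusses what remains open.

\section{Preliminaries on skein modules}
\label{sec:prelim}

Let $\langle\,,\rangle$ be the intersection form on $\Lambda=\bigoplus_i\Lambda_i.$ We may assume $\langle\mu_i,\lambda_i\rangle=1.$ The quantum torus $\T=\T_1\otimes\cdots\otimes\T_k$ has a basis $(e_v)_{v\in\Lambda}$ over $F,$ with
$$e_ue_v=A^{\langle u,v\rangle}e_{u+v}.$$
Let $\B_i$ be obtained from $\T_i$ by adjoining an element $w_i$ with $w_i^2=1$ and $w_ie_v=e_{-v}w_i$ for $v\in\Lambda_i.$ Set $\B=\bigotimes_i\B_i,$ and let $W\simeq(\Z/2)^k$ be the group generated by the $w_i.$ By Frohman and Gelca \cite{FG}, the map $\gamma_v\mapsto e_v+e_{-v}$ identifies the skein algebra $\Sk=K(\partial E\times[0,1])$ with the algebra of invariants $\T^W.$ The space $K(E)$ is a left $\Sk$-module, and we define the left $\B$-module
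$$N_E=\T\otimes_{\Sk}K(E),$$
where $W$ acts on the first factor. Note that $N_E^W=K(E).$

We first show that $N_E$ determines the skein modules of all fillings. This rests on the following lemma, which is in the spirit of the results of Gunningham, Jordan and Vazirani \cite{GJV} on the skein category of the torus.

\begin{lemma}\label{lem:twostrands}
Let $T$ be a torus, and let $\mathcal A$ be the skein algebra of banded tangles in $T\times[0,1]$ with two endpoints at each end. Then the identity of $\mathcal A$ is a linear combination of tangles disjoint from $T\times\lbrace1/2\rbrace.$
\end{lemma}
\begin{proof}
Such tangles span a two-sided ideal $\mathcal I.$ Framing strands with a constant vector field, we map the two-strand braid group of $T$ to the units of $\mathcal A/\mathcal I.$ By the Kauffman relation, a half twist $\sigma$ maps to the scalar $A.$

Place the two points so that both their coordinates differ. Let $x_j$ move the $j$-th point once around a horizontal circle, and let $y$ move the second point once around a vertical circle. The kernel of the map from pure braids to $\pi_1(T\times T)$ is normally generated by $\sigma^2,$ and it contains $\sigma x_1\sigma^{-1}x_2^{-1}.$ So in $\mathcal A/\mathcal I$ the element $x_2$ is $x_1$ times a power of $A.$ The braid $x_1x_2$ is an orbit of a circle of translations, hence central. Therefore $x_1^2$ commutes with $y$ in $\mathcal A/\mathcal I.$

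On the other hand, the torus in $T\times T$ swept out by $x_1$ and $y$ meets the diagonal once, transversely. So the commutator of $x_1$ and $y$ is conjugate to $\sigma^{\pm2},$ and $x_1y=A^{\pm2}yx_1$ in $\mathcal A/\mathcal I.$ We get $A^4=1$ in this $F$-algebra, which is therefore zero.
\end{proof}

For one torus, we drop the index $i.$ Given a primitive vector $s,$ choose $t$ with $\langle s,t\rangle=1.$ For $\eta=\pm1$ define the right $\B$-module
$$X_s^{\eta}=\B/\big((e_s+1)\B+(w-\eta)\B\big).$$
The classes $\delta_n$ of the elements $e_{nt},$ for $n\in\Z,$ form a basis, and
\begin{equation}\label{eq:action}
\delta_n\,e_{as+ct}=(-1)^aA^{-a(2n+c)}\delta_{n+c},\qquad \delta_n\,w=\eta\,\delta_{-n}.
\end{equation}

\begin{proposition}\label{prop:gluing}
For every multislope $s,$ we have
$$K(E(s))\simeq N_E\Big/\sum_{i=1}^k\big((e_{s_i}+1)N_E+(w_i+1)N_E\big).$$
\end{proposition}
\begin{proof}
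Glue a solid torus $U$ to a torus $T$ in the boundary of a $3$-manifold $Y.$ We claim that the natural map
$$K(U)\otimes_{K(T\times[0,1])}K(Y)\longrightarrow K(Y\cup U)$$
is an isomorphism. Every element of its source has the form $\emptyset\otimes x.$ By general position (see \cite{HP}), the map $K(Y)\to K(Y\cup U)$ is onto, and its kernel is spanned by differences $a\cup x-a'\cup x.$ Here $x$ is a tangle with two endpoints on $T,$ and $a,a'$ are banded arcs in a collar of $T$ which become isotopic once $U$ is attached. Insert the identity $1=\sum_jf_jg_j$ of Lemma \ref{lem:twostrands} between the arc and $x,$ where $f_j$ and $g_j$ are the two halves of a tangle missing the middle level. Then
$$\emptyset\otimes(a\cup x)=\sum_j(a\cup f_j)\otimes(g_j\cup x).$$
As $a\cup f_j=a'\cup f_j$ in $K(U),$ the claim follows.

Next, let $s$ be the meridian of $U.$ The space $K(U)$ has as a basis the cores colored by $n-1,$ for $n\geqslant1.$ The curve $\gamma_s$ acts on the $n$-th vector by $-A^{2n}-A^{-2n},$ and $\gamma_t$ sends it to the sum of its neighbors. These two curves generate the skein algebra of $T$ over $F.$ So by Equation \ref{eq:action}, $K(U)$ is isomorphic to the $w$-invariant part of $X_s^-,$ which has basis $\delta_n-\delta_{-n}.$ Filling the tori one at a time, we obtain
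$$K(E(s))\simeq\Big(\bigotimes_iX^-_{s_i}\Big)^W\otimes_{\Sk}K(E)\simeq\Big(\bigotimes_iX^-_{s_i}\Big)\otimes_{\B}N_E,$$
which is the stated quotient.
\end{proof}

A $\T$-module $N$ is \textit{holonomic} if it is an increasing union of subspaces $N_n$ such that $\dim N_n=O(n^k)$ and $e_vN_n\subset N_{n+1}$ for $v=\pm\mu_i,\pm\lambda_i.$ Holonomic modules are closed under submodules, quotients and extensions \cite{Sab}. Holonomicity of skein modules is the subject of \cite{JR}. We derive the form we need from the counting arguments of \cite{BD} and \cite{Bel}.

\begin{proposition}\label{prop:holonomic}
The module $N_E$ is holonomic.
\end{proposition}
\begin{proof}
Write $E=C\cup_\Sigma H,$ where $H$ is a handlebody of genus $g\geqslant3$ and $C$ is a compression body. Thus $C$ is a boundary connected sum of a handlebody and the $T_i\times[0,1].$ The surface $\Sigma$ contains disjoint one-holed tori $T_i'$ parallel to the $T_i,$ and we draw $\mu_i$ and $\lambda_i$ on $T_i'.$ Extend the curves $\partial T_i'$ to a family $\mathcal C$ of $3g-3-k$ curves bounding disjoint disks in $C,$ which together with the $\mu_i$ form a pants decomposition.

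In the skein algebra of $\Sigma,$ let $\mathcal F_n$ be spanned by the multicurves meeting each curve of $\mathcal C\cup\lbrace\mu_i,\lambda_i\rbrace_i$ at most $n$ times. Then $\mathcal F_n\mathcal F_m\subset\mathcal F_{n+m}.$ We write products with the left factor on the side of $C.$ Let $\pi(x)\in K(C)$ and $[x]\in K(E)$ be the images of a skein $x.$ The spaces $[\mathcal F_n]$ exhaust $K(E).$

We claim that $\dim\pi(\mathcal F_n)=O(n^{3g-3+k}).$ We argue as in \cite[Lemma 3.3]{BD}, using Dehn-Thurston coordinates. Changing the twist coordinate along $c\in\mathcal C$ inserts a braid in a neighborhood of the disk bounded by $c,$ or adds trivial circles if the multicurve misses $c.$ This multiplies the image in $K(C)$ by a non-zero scalar, modulo multicurves of $\mathcal F_n$ having fewer intersections with $\mathcal C.$ By induction, $\pi(\mathcal F_n)$ is spanned by one multicurve for each value of the remaining $3g-3+k$ coordinates. Each of these is $O(n),$ which proves the claim.

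Let $(\phi_c)$ be the basis of $K(H)$ given by admissible colorings of a trivalent spine, with $\phi_0=\emptyset.$ The number $h(n)$ of colorings with all colors at most $n$ has order $n^{3g-3}.$ For these colorings, Belletti \cite[Section 3]{Bel} constructs skeins $V_{n,c}$ on $\Sigma$ such that $V_{n,c}\,\phi_{c'}$ is $\phi_0$ if $c=c'$ and $0$ otherwise. The skein $V_{n,c}$ is a polynomial of degree at most $2n$ in each meridian of the spine, times the colored spine pushed into $\Sigma.$ Hence it lies in $\mathcal F_{Bn}$ for a constant $B.$

Suppose that $b_1,\ldots,b_d\in\mathcal F_n$ have independent images in $K(E).$ Pairing with the $\phi_{c'}$ shows that the $d\,h(n)$ elements $\pi(b_jV_{n,c})$ of $\pi(\mathcal F_{(B+1)n})$ are independent. Therefore $\dim[\mathcal F_n]=O(n^k).$

Finally, let $N_n=\sum_ue_u\otimes[\mathcal F_n],$ where $u$ runs over the vectors with all coordinates in $\lbrace0,1\rbrace.$ Let $v=\pm\mu_i$ or $\pm\lambda_i.$ One of $u+v$ and $u-v$ is again such a vector. We have $\gamma_v[x]=[\gamma_vx],$ and $e_u\gamma_v$ is a combination of $e_{u+v}$ and $e_{u-v}$ with non-zero coefficients. So $e_vN_n\subset N_{n+1},$ and the $N_n$ exhaust $N_E.$
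\end{proof}

\section{Holonomic modules and their seminorms}
\label{sec:holonomic}

Let $N$ be a $\T$-module and let $v=(v_1,\ldots,v_k)$ with $0\neq v_i\in\Lambda_i.$ The $e_{v_i}^{\pm1}$ generate a commutative Laurent polynomial ring $F[v],$ with fraction field $F(v).$ We set
$$\|v\|_N=\dim_{F(v)}F(v)\otimes_{F[v]}N,$$
and $\|v\|_N=0$ if some $v_i$ is zero. This is additive in short exact sequences, and multiplying one $v_i$ by an integer $n$ multiplies it by $|n|.$ Let $m(N)$ be the sum of $\|t\|_N$ over the $2^k$ \textit{coordinate multislopes}, those with $t_i\in\lbrace\mu_i,\lambda_i\rbrace$ for all $i.$

We will often reduce to one torus by \textit{localizing}. Given $v'=(v_2,\ldots,v_k),$ the space $N'=F(v')\otimes_{F[v']}N$ is a $\T_1$-module with scalars in the field $F'=F(v'),$ and $\|v_1\|_{N'}=\|(v_1,v')\|_N.$ The next three lemmas are variants of standard facts on $q$-difference modules, see \cite{Sab} and \cite{LS}.

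\begin{lemma}\label{lem:length}
Over any field containing $F,$ a non-zero $\T$-module $N$ has $m(N)\geqslant1.$ Hence $N$ has finite length if $m(N)$ is finite. If $N$ is holonomic, then all ranks $\|v\|_N$ are finite.
\end{lemma}
\begin{proof}
Let $x=e_{\mu_1}$ and $y=e_{\lambda_1},$ so that $xy=A^2yx.$ Suppose that a non-zero polynomial in $x$ kills $u\neq0.$ After extending scalars, $u$ is a finite sum of generalized eigenvectors $u_\alpha$ of $x.$ Choose $\alpha$ such that $u_\alpha\neq0$ and no eigenvalue $A^{2j}\alpha$ with $j>0$ occurs. If $p$ is monic of degree $d,$ then $p(y)u$ has the non-zero component $y^du_\alpha.$ So $N$ is not torsion for both $x$ and $y.$ We localize at one for which it is not torsion, and repeat with the other tori. This gives $m(N)\geqslant1,$ and finite length follows by additivity.

If $N$ is holonomic and $r$ of its elements are independent over $F[v],$ their multiples by monomials give $\dim N_n\geqslant c\,r\,n^k$ for large $n,$ where $c>0$ depends only on $v.$ So $r$ is bounded.
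\end{proof}

\begin{lemma}\label{lem:seminorm}
Over any field containing $F,$ if all ranks of $N$ are finite, then $\|\cdot\|_N$ extends continuously to real vectors as a seminorm in each variable.
\end{lemma}
\begin{proof}
It is enough to prove the triangle inequality for integer vectors, and by localizing we may assume $k=1.$ Let $u,v$ be linearly independent. Let $U\subset N$ be spanned by $\|u+v\|_N$ elements which are independent over the polynomials in $e_{u+v}.$ Set
$$h(m,n)=\dim\sum_{0\leqslant i\leqslant m,\ 0\leqslant j\leqslant n}e_u^ie_v^jU.$$
This is the Hilbert function of a finitely generated bigraded module over a skew polynomial ring with two variables of degree $(1,0)$ and two of degree $(0,1).$ So $h(m,n)=amn+bm+cn+d$ for large $m$ and $n,$ with $a\geqslant0.$ For fixed $n,$ the growth rate in $m$ is the rank of a submodule over the polynomials in $e_u,$ so $an+b\leqslant\|u\|_N.$ Hence $a=0$ and $b\leqslant\|u\|_N,$ and similarly $c\leqslant\|v\|_N.$ We conclude since $h(m,m)\geqslant(m+1)\|u+v\|_N.$
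\end{proof}

\begin{lemma}\label{lem:index}
Let $N$ be holonomic and let $s_1\in\Lambda_1$ be primitive. Then the kernel $Z$ and the cokernel $Q$ of $e_{s_1}+1$ on $N$ are holonomic over $\T_2\otimes\cdots\otimes\T_k.$ For every $s'=(s_2,\ldots,s_k),$
\begin{equation}\label{eq:index}
\|s'\|_Q-\|s'\|_Z=\|(s_1,s')\|_N.
\end{equation}
Moreover,
\begin{equation}\label{eq:sizes}
m(Z)\leqslant m(N)/|s_1|\qquad\textrm{and}\qquad m(Q)+m(Z)\leqslant3\,|s_1|\,m(N).
\end{equation}
\end{lemma}
When no torus is left, holonomic means finite dimensional, and both $\|\cdot\|$ and $m$ stand for the dimension.
\begin{proof}
Let $x=e_{s_1}$ and $y=e_t,$ with $\langle s_1,t\rangle=1.$ The spaces $y^jZ$ are eigenspaces of $x$ for the distinct eigenvalues $-A^{2j}.$ So $(n+1)\dim(Z\cap N_n)\leqslant\dim N_{cn}$ for a constant $c,$ and $Z$ is holonomic.

Similarly, $y^j$ induces an isomorphism $Q\to N/(x+A^{2j})N.$ Let $l_0,\ldots,l_n$ be the Lagrange polynomials for the points $-A^{2j},$ $0\leqslant j\leqslant n.$ If $u_1,\ldots,u_d\in N_n$ are independent in $Q,$ then the elements $l_j(x)y^ju_a$ are independent in $N,$ as one sees in each of these quotients. So $(n+1)d\leqslant\dim N_{cn}$ for a constant $c,$ and $Q$ is holonomic.

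For Equation \ref{eq:index}, localize at $s'$ and set $R=F'[x^{\pm1}].$ By Lemma \ref{lem:length}, there is a finitely generated $R$-submodule $L\subset N'$ such that $N'=\sum_{j\in\Z}y^jL$ and $N'/L$ is torsion. Some non-zero polynomial $p(x)$ maps $yL$ and $y^{-1}L$ into $L.$ Then $p(A^{-2j}x)$ maps $y^{j\pm1}L$ into $y^jL,$ and it is non-zero at $x=-1$ for all but finitely many $j.$ So the localization of $N'$ at the ideal $(x+1)$ is a finitely generated module over a discrete valuation ring. For such a module, the dimensions of the cokernel and the kernel of a uniformizer differ by the rank.

Finally, the submodule $\bigoplus_jy^jZ$ of $N$ has rank $|\langle t_1,s_1\rangle|\,\|t'\|_Z$ at a multislope $(t_1,t').$ Summing over coordinate multislopes gives $|s_1|\,m(Z)\leqslant m(N).$ Equation \ref{eq:index} and Lemma \ref{lem:seminorm} give $m(Q)\leqslant m(Z)+|s_1|\,m(N).$
\end{proof}

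In \cite{Det1}, the slopes to be avoided are those of the sides of the Newton polygons of annihilating polynomials. With several tori, we replace the polygons by the invariant of Bieri-Strebel \cite{BS} and Brookes-Groves \cite{BG}. Let $I\subset\T$ be a left ideal and let $\xi:\Lambda\to\RR$ be linear. The \textit{initial form} of a non-zero element of $\T$ is the sum of its terms on which $\xi$ is largest. The initial forms of the elements of $I$ span a left ideal $\mathrm{in}_\xi I.$ We use the following consequence of the theory of Gr\"obner bases:

\begin{theorem}\cite{Wad}\label{thm:fan}
The set $\Delta(I)=\lbrace\xi \ | \ \mathrm{in}_\xi I\neq\T\rbrace$ is a finite union of rational polyhedral cones.
\end{theorem}

\begin{proposition}\label{prop:generic}
Let $N$ be holonomic. There is a non-zero polynomial $D_N$ on $\Lambda\otimes\RR,$ homogeneous in each of the $k$ vector variables, such that:
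\begin{enumerate}
\item If $s$ is a multislope with $D_N(s)\neq0,$ then $N$ is a finitely generated projective $F[s]$-module.
\item The function $\|\cdot\|_N$ is multilinear on each connected component of $\lbrace D_N\neq0\rbrace.$
\end{enumerate}
\end{proposition}
\begin{proof}
By Lemma \ref{lem:length}, $N$ is a finite sum of cyclic submodules. Let $\T/I$ be one of them, and let $P\neq0$ be the linear span of a cone of $\Delta(I).$ We first find a multislope $t$ such that no non-zero $\xi\in P$ vanishes on all the $t_i.$

Choose $\xi$ in the cone which lies in no proper rational subspace of $P.$ Its kernel $\Lambda_0\subset\Lambda$ is the annihilator of $P.$ The module $N_\xi=\T/\mathrm{in}_\xi I$ is non-zero and graded by $\Lambda/\Lambda_0.$ It is holonomic, because the initial forms of a finite dimensional subspace of $I$ span a space of the same dimension, involving no new monomials. By Lemma \ref{lem:length}, we have $0<\|t\|_{N_\xi}<\infty$ for a coordinate multislope $t.$ Now grade $N_\xi$ by the quotient of $\Lambda$ by $\Lambda_0+\sum_i\Z t_i.$ The graded pieces are $F[t]$-modules. They all have the same rank, since the $e_v$ permute them transitively. So this quotient is finite, which is the required property of $t.$

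Let $\xi_1,\ldots,\xi_d$ be a basis of $P.$ We have shown that some $d\times d$ minor of the matrix $(\xi_a(s_i))$ is not identically zero as a function of $s.$ Let $D_N$ be the product of one such minor for each cone of each of our cyclic submodules, and of one non-zero linear form in each $s_i.$

Suppose that $D_N(s)\neq0.$ Put a Euclidean norm on $(\Lambda/\sum_i\Z s_i)\otimes\RR,$ and write $\bar u$ for the class of $u\in\Lambda.$ No unit linear form $\xi$ on this space lies in $\Delta(I).$ So for each of them, $I$ contains an element $p=1+\sum c_ve_v$ with $\xi(v)<0$ for all $v$ in the sum. By compactness, finitely many $p$ suffice, and we can require $\xi(v)\leqslant-\epsilon$ for a fixed $\epsilon>0.$ If $\bar u$ is long enough, take for $\xi$ the scalar product with the unit vector in the direction of $\bar u.$ The relation $e_up\in I$ then expresses $e_u$ modulo $I$ through elements $e_{u+v}$ with $\bar u+\bar v$ shorter than $\bar u.$ Hence $\T/I$ is spanned by the $e_u$ with $\bar u$ in a finite set, and $N$ is finitely generated over $F[s].$

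The locus where this module is not locally free is a proper closed subset of an algebraic torus. Because $N$ is a $\T$-module, the locus is invariant under multiplying any coordinate by $A^2.$ These translations generate a Zariski dense subgroup, so the locus is empty. This proves (1).

For (2), keep such an $s$ and localize at $s'=(s_2,\ldots,s_k).$ We use $x,y$ and $R$ as in the proof of Lemma \ref{lem:index}. The $R$-module $N'$ is Noetherian. So each $u\in N'$ is killed by a monic polynomial in $y,$ and by a monic polynomial in $y^{-1},$ with coefficients in $R.$ Multiply these on the left by a large positive and a large negative power of $y,$ and add them. We get an element $p$ killing $u$ whose Newton polygon has no side parallel to $s_1.$

Thus $N'$ is a quotient of a finite sum $N''$ of modules $\T_1/\T_1p$ of this kind, with scalars in $F'.$ The rank of $\T_1/\T_1p$ at $v$ is the length of the image of the Newton polygon of $p$ under $\langle v,\cdot\rangle.$ So $\|\cdot\|_{N''}$ is piecewise linear, with corners in rational directions other than $\pm s_1.$ By Lemma \ref{lem:seminorm} it is the sum of $\|\cdot\|_{N'}$ and another convex function. Hence $\|\cdot\|_{N'}$ is linear wherever $\|\cdot\|_{N''}$ is.

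Every point of $\lbrace D_N\neq0\rbrace$ lies in a product of open convex cones contained in this set. On such a product, we have shown that $\|\cdot\|_N$ is linear in each variable when the others are rational. By continuity it is multilinear there, and (2) follows by connectedness.
\end{proof}

\section{A dimension formula for Dehn-fillings}
\label{sec:formula}

Let $N$ be a $\B$-module which is holonomic over $\T,$ and let $s_i\in\Lambda_i$ be primitive. The element $w_ie_{s_i}$ is an involution, and
$$(e_{s_i}+1)\,w_ie_{s_i}=w_i\,(e_{s_i}+1).$$
So for $\eta=\pm1$ we have a map between eigenspaces
\begin{equation}\label{eq:complex}
e_{s_i}+1:\ N^{w_ie_{s_i}=\eta}\longrightarrow N^{w_i=\eta}.
\end{equation}
Let $Z_{s_i}^\eta N$ and $Q_{s_i}^\eta N$ be its kernel and cokernel. They are modules over the remaining $\B_j,$ and their sums over $\eta$ are the modules $Z$ and $Q$ of Lemma \ref{lem:index}. Proposition \ref{prop:gluing} says that
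\begin{equation}\label{eq:iterated}
K(E(s))\simeq Q^-_{s_k}\cdots Q^-_{s_1}N_E.
\end{equation}

By the snake lemma, the formula $\Phi^\eta_{s_i}[N]=[Q^\eta_{s_i}N]-[Z^\eta_{s_i}N]$ defines a homomorphism between Grothendieck groups of holonomic modules. The homomorphisms for two different tori commute. Indeed, the two maps (\ref{eq:complex}) form a commutative square, and both composites compute the Euler characteristic of its total complex. When no torus is left, the Grothendieck group is $\Z.$ We set
$$R_{s_i}=\Phi^-_{s_i}+\Phi^+_{s_i},\qquad L_{s_i}=\Phi^-_{s_i}-\Phi^+_{s_i}.$$
Repeated use of Equation \ref{eq:index} gives
\begin{equation}\label{eq:rank}
R_{s_k}\cdots R_{s_1}[N]=\|s\|_N.
\end{equation}
The operator $L_{s_i},$ by contrast, barely depends on the slope. We prove this by recognizing it as the pairing of a Fredholm module with $K$-theory, in the sense of Connes \cite{Con}.

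\begin{lemma}\label{lem:parity}
Let $k=1$ and let $N$ be a holonomic $\B$-module. Then the integer $L_s[N]$ depends only on the class of $s$ modulo $2.$
\end{lemma}
\begin{proof}
Left multiplication by $e_s+1$ gives a projective resolution
$$0\longrightarrow(1+\eta\,we_s)\B\longrightarrow(1+\eta\,w)\B\longrightarrow X^\eta_s\longrightarrow0.$$
So $Q^\eta_sN$ and $Z^\eta_sN$ are $\mathrm{Tor}_0^{\B}$ and $\mathrm{Tor}_1^{\B}$ of the pair $(X^\eta_s,N).$ We compute them by resolving $N$ instead. The algebra $\T$ is Noetherian of global dimension one \cite{MP}, and so is $\B,$ as $2$ is invertible. Hence there is a resolution
$$0\longrightarrow\B^rp_1\overset{d}{\longrightarrow}\B^rp_0\longrightarrow N\longrightarrow0,$$
where $p_0,p_1$ are idempotent matrices over $\B$ and $d=p_1dp_0$ acts on the right. This resolution is chosen independently of $s.$

Identify both $X_s^+$ and $X_s^-$ with the vector space $X$ with basis $(\delta_n).$ Write $b^\pm$ for the operators by which $b\in\B$ acts, and use the same notation for matrices. Let $J$ be the diagonal operator on $X$ equal to $1$ on $\delta_n$ for $n\geqslant0$ and to $-1$ for $n<0,$ and set $b'=Jb^-J.$ By Equation \ref{eq:action}, the operator $b^+-b'$ has finite rank for every $b.$ Define $\varphi_s(b)=\tr(b^+-b').$

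Let $\mathrm{ind}$ denote the dimension of the kernel minus that of the cokernel. We have
$$\Phi^+_s[N]=-\mathrm{ind}\big(d^+:X^rp_1^+\to X^rp_0^+\big),\qquad\Phi^-_s[N]=-\mathrm{ind}\big(d':X^rp_1'\to X^rp_0'\big).$$
If two idempotent operators $p,p'$ differ by an operator $f=p-p'$ of finite rank, then the map from the image of $p$ to the image of $p'$ induced by $p'$ has index $\tr f.$ Indeed, $p$ induces an inverse modulo finite rank, so the index is
$$\tr(p-pp'p)-\tr(p'-p'pp')=\tr\big((p+p')f\big)=\tr f+\tr(pf-fp)=\tr f.$$
The resulting maps $X^rp_j^+\to X^rp_j'$ intertwine $d^+$ and $d'$ modulo finite rank. By additivity of the index,
$$L_s[N]=\varphi_s(p_1)-\varphi_s(p_0).$$

It remains to see that $\varphi_s$ depends only on $s$ modulo $2.$ The operators $b'$ and $b^-$ have the same diagonal entries. So $\varphi_s(e_v)=0,$ and $\varphi_s(e_vw)$ is twice the sum of the diagonal entries of $(e_vw)^+.$ For $v=as+ct,$ Equation \ref{eq:action} gives a non-zero diagonal entry only when $2n+c=0,$ and that entry is $(-1)^a.$ Thus $\varphi_s(e_vw)$ equals $2$ if $v\equiv0$ modulo $2,$ equals $-2$ if $v\equiv s$ modulo $2,$ and vanishes otherwise.
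\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:filling}, parts (1) and (2)]
Consider the Euler characteristic
$$\chi(s)=\Phi^-_{s_k}\cdots\Phi^-_{s_1}[N_E]=2^{-k}\sum_{I\subset\lbrace1,\ldots,k\rbrace}\ \prod_{i\in I}R_{s_i}\prod_{j\notin I}L_{s_j}\,[N_E].$$
As the operators commute, any one of the $L_{s_j}$ can be applied last. By Lemma \ref{lem:parity}, we may then replace each $s_j$ with $j\notin I$ by a fixed representative of its class modulo $2.$ Let $\varepsilon$ be the class of $s$ modulo $2.$ For these representatives, write $\prod_{j\notin I}L_{s_j}[N_E]=[N'_{I,\varepsilon}]-[N''_{I,\varepsilon}],$ a difference of holonomic modules for the tori in $I.$ By Equation \ref{eq:rank},
\begin{equation}\label{eq:formula}
\chi(s)=2^{-k}\sum_{I\subset\lbrace1,\ldots,k\rbrace}\Big(\|s_I\|_{N'_{I,\varepsilon}}-\|s_I\|_{N''_{I,\varepsilon}}\Big),\qquad s_I=(s_i)_{i\in I}.
\end{equation}
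Only finitely many modules appear here as $s$ varies.

The term with $I=\lbrace1,\ldots,k\rbrace$ is $2^{-k}\|s\|_{N_E}.$ The extension $F(s)/F(\gamma_{s_1},\ldots,\gamma_{s_k})$ is Galois with group $W,$ and $N_E^W=K(E).$ So $\|s\|_{N_E}=\|s\|_E$ by Galois descent, and this is a seminorm in each variable by Lemma \ref{lem:seminorm}.

We now compare $\chi(s)$ with the dimension. Set $Y_0=N_E,$ and let $Y_j=Q^-_{s_j}Y_{j-1}$ and $Z_j=Z^-_{s_j}Y_{j-1}.$ Then $[Y_j]=\Phi^-_{s_j}[Y_{j-1}]+[Z_j],$ and Equation \ref{eq:iterated} gives
\begin{equation}\label{eq:error}
\dim K(E(s))=\chi(s)+\sum_{j=1}^k\Phi^-_{s_k}\cdots\Phi^-_{s_{j+1}}[Z_j].
\end{equation}

Let $D$ be the product of the polynomials of Proposition \ref{prop:generic} for $N_E$ and for all the modules in Equation \ref{eq:formula}. If $D(s)\neq0,$ then $N_E$ is projective over $F[s].$ So $e_{s_j}+1$ is injective on $N_E/\sum_{i<j}(e_{s_i}+1)N_E,$ which contains $Y_{j-1}$ as a direct summand. Thus all $Z_j$ vanish and $\dim K(E(s))=\chi(s).$ On a connected component of $\lbrace D\neq0\rbrace,$ each term of Equation \ref{eq:formula} is multilinear in $s_I.$ This proves (1).

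For an arbitrary multislope, apply the first inequality of (\ref{eq:sizes}) at the $j$-th torus and the second at all the others. This bounds the $j$-th term of Equation \ref{eq:error}, and we obtain
\begin{equation}\label{eq:errorbound}
\big|\dim K(E(s))-\chi(s)\big|\leqslant3^{k-1}\,m(N_E)\,|s_1|\cdots|s_k|\,\sum_{j=1}^k|s_j|^{-2}.
\end{equation}
By Lemma \ref{lem:seminorm}, the term of Equation \ref{eq:formula} indexed by $I$ is $O(\prod_{i\in I}|s_i|).$ This proves (2).
\end{proof}

\section{Skein modules and short geodesics}
\label{sec:hyperbolic}

To show that the leading term does not degenerate for a hyperbolic manifold, we use the following lower bound:

\begin{theorem}\cite[Theorem 1.5]{Det2}\label{thm:lower}
For a closed oriented $3$-manifold $M,$ the dimension of $K(M)$ is at least the number of isolated non-central $\mathrm{SL}_2(\CC)$-characters of $\pi_1(M).$
\end{theorem}

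The characters we count come from hyperbolic cone structures on $E(s)$ whose cone angles along the cores are multiples of $2\pi.$

\begin{lemma}\label{lem:cone}
If the interior of $E$ is hyperbolic of finite volume, there is $c>0$ such that $\dim K(E(s))\geqslant c\,|s_1|\cdots|s_k|$ whenever all $|s_i|$ are large enough.
\end{lemma}
\begin{proof}
We recall the description of the character variety of $E$ near a lift of the holonomy, see \cite{Th}, \cite{NZ} and \cite[Appendix B]{BP}. There are a polydisk $P\subset\CC^k$ of radius $r<1$ centered at $0,$ irreducible representations $\rho_u$ for $u\in P,$ homomorphisms $\sigma_i:\Lambda_i\to\lbrace\pm1\rbrace$ and holomorphic functions $\tau_i$ on $P,$ such that
$$\tr\rho_u(v)=2\,\sigma_i(v)\cosh\big(u_i(p+q\tau_i(u))/2\big)\qquad\textrm{for } v=p\mu_i+q\lambda_i.$$
Each $\tau_i$ is even in every variable, and $\tau_i(0)\notin\RR.$ The characters of the $\rho_u$ identify $P/\lbrace\pm1\rbrace^k$ with an open subset of the character variety. After shrinking $P,$ we have $|p+q\tau_i(u)|\geqslant c_0(|p|+|q|)$ for some $c_0>0.$

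Write $s_i=p_i\mu_i+q_i\lambda_i.$ Choose integers $n_i$ with $1\leqslant n_i\leqslant c_0r|s_i|/4\pi$ and $(-1)^{n_i}=\sigma_i(s_i).$ The holomorphic map
$$u\longmapsto\left(\frac{2\pi\sqrt{-1}\,n_i}{p_i+q_i\tau_i(u)}\right)_{1\leqslant i\leqslant k}$$
sends $P$ into a compact subset of $P.$ It is therefore a contraction for the Poincar\'e metric, and has a unique fixed point $u.$ As $0<|u_i|<1,$ the group $\rho_u(\pi_1T_i)$ is diagonalizable. Since $\rho_u(s_i)$ has trace $2,$ it is the identity. So $\rho_u$ is an irreducible representation of $\pi_1(E(s)).$

A nearby character of $\pi_1(E(s))$ comes from a point close to $u$ which solves the same equations, hence equals $u.$ So the character of $\rho_u$ is isolated. Changing the sign of $u_i$ changes the sign of $n_i,$ so distinct choices of positive $n_i$ give distinct characters. The lemma follows from Theorem \ref{thm:lower}.
\end{proof}

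\begin{proof}[Proof of Theorem \ref{thm:filling}, part (3)]
By part (2) and Lemma \ref{lem:cone}, the inequality holds for multislopes with all $|s_i|$ large. The directions of such multislopes are dense, so it extends to all $s$ by homogeneity and continuity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:geodesics} and Corollary \ref{cor:finite}]
For a closed hyperbolic manifold $M,$ the ratio of $\dim K(M)$ to $\prod_{\gamma\ \mathrm{short}}\ell(\gamma)^{-1/2}$ is finite. It is positive by Theorem \ref{thm:lower}, since a lift of the holonomy is an isolated character by Weil's rigidity theorem. So it is enough to prove the following: any sequence of distinct closed hyperbolic manifolds of volume at most $V$ has a subsequence along which this ratio stays between two positive constants, and along which the dimension tends to infinity.

By J\o rgensen and Thurston \cite{Th}, a subsequence has the form $M_n=E(s^{(n)}).$ Here $E$ is a fixed manifold with hyperbolic interior, every $|s_i^{(n)}|$ tends to infinity, and $M_n$ converges geometrically to the interior of $E.$ Parts (2) and (3) of Theorem \ref{thm:filling} show that $\dim K(M_n)$ is comparable to $\prod_i|s_i^{(n)}|.$ By Neumann and Zagier \cite{NZ}, the core of the $i$-th solid torus is a geodesic of length comparable to $|s_i^{(n)}|^{-2}.$ By geometric convergence, the other short geodesics of $M_n$ are bounded in number and have lengths bounded away from $0.$ Both statements follow.
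\end{proof}

\section{Comments and possible extensions}
\label{sec:comments}

1) We do not know whether Corollary \ref{cor:finite} holds without the bound on the volume. Our proof of Theorem \ref{thm:geodesics} is by compactness and gives no control of $C$ in terms of $V.$ It says nothing about a sequence of manifolds whose volumes grow while their injectivity radii stay bounded below.

\medskip

2) Equation \ref{eq:formula} holds for every multislope, but on the hypersurface $D=0$ we only determine the dimension up to the error (\ref{eq:errorbound}). For two boundary tori this error is bounded once both slopes are long. Indeed, number the tori so that $m(N_E)<|s_1|\leqslant|s_2|.$ The inequalities (\ref{eq:sizes}) give $Z_1=0$ and $\dim Z_2\leqslant3\,m(N_E),$ so that
$$0\leqslant\dim K(E(s))-\chi(s)\leqslant3\,m(N_E).$$

\medskip

3) Theorem \ref{thm:filling} applies to families of Heegaard splittings. Compose the gluing map of a splitting with a product $t_1^{n_1}\cdots t_k^{n_k}$ of powers of Dehn twists, along curves which may intersect. The resulting manifolds are fillings of the exterior of one link, obtained by pushing the curves to different levels. So outside a hypersurface, their dimensions are given by finitely many polynomials of degree at most one in each $n_i.$ The same is true for mapping tori.

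\medskip

4) For one boundary torus, it would be interesting to compare $\|\cdot\|_E$ with the Culler-Shalen seminorms, and to know which boundary slopes appear as corners of its unit ball.

\end{document}
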